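\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\N}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fv}{\mathfrak v}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{A secondary term in the divisor problem for binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an irreducible binary cubic form and $K$ its cubic field. We prove that the sum of $d(|f(x,y)|)$ over $1\le x,y\le X$ is
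$c_0X^2\log X+c_1X^2+c_2X^{3/2}+O(X^{3/2-\delta})$, where $c_2$ is an explicit positive multiple of $\zeta(1/2)\zeta_K(1/2)$. This gives the true size of the remainder in the divisor problem for $f$ whenever $\zeta_K(1/2)\ne0$, for example for $x^3+2y^3$. For smooth sums the error term is $O(X^{1+\epsilon})$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the average of the divisor function over the values of an irreducible binary cubic form $f$. The sum of $d(|f(x,y)|)$ over a square of side $X$ has main terms of sizes $X^2\log X$ and $X^2$, and the divisor problem for $f$ asks for the size of the remainder. The main terms come from counting points in the lattices on which $f$ is divisible by a given modulus, as though the points were evenly spread. Some of these lattices are concentrated on lines that run in a rational direction of small height. These lattices turn out to determine the remainder.

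Greaves [Gr] obtained the first asymptotic formula, with remainder $O(X^{27/14+\epsilon})$. Daniel [Da] used the geometry of numbers to reach $O(X^{15/8+\epsilon})$, and as far as we know this has remained the best bound. (We quote both results in the form given in [Br].) Browning [Br] obtained $O(X^{7/4+\epsilon})$ for products of three linear forms, and Leung and Pandey [LP] have recently saved a power for the quartic form $x^4+y^4$. We know of no earlier lower bound for the remainder.

We show that the remainder is $c_2X^{3/2}+O(X^{3/2-\delta})$, and we calculate $c_2$. The new term is a relative of the secondary term that Getz [Ge] found for zeros of quadratic forms. The central values in $c_2$ are the analogue, for a cubic field, of the four zeta values in Zagier's formula [Z] for the integral of three Eisenstein series.

\section{Divisor sums over a cubic form}

Let $f$ be a cubic form which is irreducible in $\ZZ[x,y]$. Let $\theta$ be a root of $f(t,1)$ and $K=\QQ(\theta)$. For a bounded, compactly supported function $w$ on $\RR^2$ put
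$$S(w;X)=\sum_{0\ne v\in\ZZ^2}d(|f(v)|)\,w(v/X)$$
and
$$E(w;X)=S(w;X)-\int_{\RR^2}w(x/X)\big(A_f\log|f(x)|+B_f\big)\,dx .$$
The constants $A_f$ and $B_f$ are defined in Section 4.

For a prime $p$, or for $p=\infty$, consider the elliptic integral
$$\Omega_p(x)=\int_{\QQ_p}\big|f(t,1)(x_1-tx_2)\big|_p^{-1/2}\,dt .$$
Here $\ZZ_p$ has measure $1$. For finite $p$ let
$$\tau_p=\int_{\ZZ_p^2}\big(1+\operatorname{ord}_pf(x)\big)\,\Omega_p(x)\,dx>0 .$$
Writing $\zeta_p$ and $\zeta_{K,p}$ for the Euler factors at $p$ of $\zeta$ and $\zeta_K$, we set
$$\mathfrak S=\frac12\,\zeta(\tfrac12)\,\zeta_K(\tfrac12)\prod_p\frac{\tau_p}{\zeta_p(\frac12)\zeta_{K,p}(\frac12)} .$$
We shall see that the product converges absolutely, so that it is positive.

\begin{theorem}
Let $\mathcal P$ be a convex polygon, no side of which is parallel to a real line on which $f$ vanishes. Then for some $\delta>0$,
$$E(1_{\mathcal P};X)=\mathfrak S\,X^{3/2}\int_{\mathcal P}\Omega_\infty(x)\,dx+O(X^{3/2-\delta}).$$
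\end{theorem}

The hypothesis holds when the sides have rational directions. In particular
$$\sum_{1\le x,y\le X}d(|f(x,y)|)=c_0X^2\log X+c_1X^2+c_2X^{3/2}+O(X^{3/2-\delta}),$$
and $c_2\neq0$ if and only if $\zeta_K(1/2)\ne0$. For $f=x^3+2y^3$ the quotient $\zeta_K/\zeta$ is the $L$-function of the weight one form $\eta(6z)\eta(18z)$. This form is positive on the imaginary axis, so its Mellin transform is positive, and $c_2>0$. There are infinitely many cubic fields with $\zeta_K(1/2)\neq0$, by [SST].

For smooth weights the error term is essentially the square root of the number of terms.

\begin{theorem}
Let $R\ge1$. Let $w$ be smooth and supported in the part of a fixed disc where $|f|\ge1/R$, and suppose that its derivatives of order $j$ are $O(R^j)$ for $0\le j\le10$. Then
$$E(w;X)=\mathfrak S\,X^{3/2}\int_{\RR^2}w(x)\Omega_\infty(x)\,dx+O(R^{12}X^{1+\epsilon}).$$
\end{theorem}

We prove Theorem 2 in Sections 3--7 and Theorem 1 in Sections 8--10. Implied constants may depend on $f$, on $\epsilon$, and on the disc or polygon. We always write $\sigma=\Re z$.

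\section{Preliminary reductions}

Let $\OO$ be the ring of integers of $K$ and $d_K$ the divisor function on its ideals. Put
$$\ell(v)=v_1-\theta v_2,\qquad \fd=\OO+\theta\OO,\qquad \fv(v)=\ell(v)\fd^{-1}.$$
For $0\neq v\in\ZZ^2$ the ideal $\fv(v)$ is integral, and by Gauss's lemma its norm is $|f(v)|$. For an integral ideal $\fb$ let
$$\Lambda(\fb)=\{v\in\ZZ^2:\ell(v)\in\fb\fd\},\qquad D(\fb)=[\ZZ^2:\Lambda(\fb)],$$
and
$$\kappa(\fb)=\N\fb/D(\fb)=[\fd:\ell(\ZZ^2)+\fb\fd].$$
Both $D$ and $\kappa$ are products of local factors, one for each rational prime. Let $\cont(\fb)$ be the largest rational integer dividing $\fb$. We call $p$ \emph{bad} if it divides $f(1,0)$ or the discriminant of $f$, and \emph{good} otherwise. The letter $\fe$ will denote a fractional ideal, supported above the bad primes, taken from a finite set that depends only on $f$.

\subsection{Some lemmas}

\begin{lemma}
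The functions $\kappa$ and $\cont$ have the same factors at good primes, and $\kappa(\fb)\asymp\cont(\fb)$. For each $k\ge1$ we have
$$1_{\kappa(\fb)=k}=\sum_{\fj\mid\fb}\gamma_k(\fj),$$
where $\gamma_k(\fj)$ is a product of local factors, is $O(1)$, and vanishes unless $\fj=\fe kj$ with $j$ a positive integer.
\end{lemma}

\begin{lemma}
There is a function $c(\fc)$, multiplicative over rational primes, such that
$$d(|f(v)|)=\sum_{\fc\mid\fv(v)}c(\fc)\,d_K(\fv(v)/\fc).$$
It is supported on ideals $\fc=\fe r\fa$, where $r$ is a product of distinct good primes and $\N\fa\mid r$. Moreover $c(\fc)\ll r^\epsilon$.
\end{lemma}

For a fractional ideal $\fn$ let $\lambda(\fn)$ be the least length of a non-zero $v\in\QQ^2$ with $\ell(v)\in\fn\fd$. Then $\lambda(n\fn)=n\lambda(\fn)$ for rational $n>0$, and $\lambda(\fe\fn)\asymp\lambda(\fn)$. The next estimate is of the kind used in [Da].

\begin{lemma}
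For $0<\sigma<2$ we have $\sum_{\N\fn\le Q}\lambda(\fn)^{-\sigma}\ll Q^{1-\sigma/2+\epsilon}$, the sum being over integral ideals.
\end{lemma}

The proofs are at the end of this section.

\subsection{The basic formula}

Write $u\wedge v=u_1v_2-u_2v_1$ and $\hat w(\xi)=\int w(x)e(-x\wedge\xi)\,dx$. With this convention the dual of a lattice $\Lambda$ of covolume $D$ is $\Lambda/D$. Let $w$ be smooth with compact support in $\{f\ne0\}$, and put
$$w_z=w\,|f|^{z/2},\qquad V(z)=(1-9z^2)e^{\Delta z^2},$$
where $\Delta>0$ is fixed. For $\sigma>0$,
$$d_K(\fn)=\frac1{\pi i}\int_{(\sigma)}\sum_{\fa\mid\fn}\Big(\frac{\N\fn^{1/2}}{\N\fa}\Big)^zV(z)\frac{dz}z,$$
because $V$ and the sum over $\fa$ are even in $z$. We insert this into Lemma 2, write $\fb=\fc\fa$, and apply Poisson summation on $\Lambda(\fb)$. For $1<\sigma<2$ the result is
\begin{equation}\label{basic}
S(w;X)=\frac1{\pi i}\int_{(\sigma)}X^{2+3z/2}\big(Z(z)\hat w_z(0)+\mathcal D(z)\big)V(z)\frac{dz}z,
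\end{equation}
where
$$Z(z)=\sum_{\fc\mid\fb}\frac{c(\fc)\N\fc^{z/2}}{\N\fb^zD(\fb)},\qquad
\mathcal D(z)=\sum_{\fc\mid\fb}\frac{c(\fc)\N\fc^{z/2}}{\N\fb^zD(\fb)}\sum_{0\ne h\in\Lambda(\fb)}\hat w_z\Big(\frac{Xh}{D(\fb)}\Big).$$
These sums over pairs $(\fc,\fb)$ converge absolutely. Indeed $\Lambda(\fb)/D(\fb)$ is a union of $D(\fb)$ translates of $\ZZ^2$, and $\zeta_K(\sigma)\sum|c(\fc)|\N\fc^{-\sigma/2}$ is finite.

\subsection{Proof of first lemma}

\begin{proof}
Let $\phi(\alpha)$ be the coefficient of $\theta^2$ when $\alpha$ is written in the basis $1,\theta,\theta^2$. The pairing $\phi(\alpha\beta)$ is non-degenerate. We complete at $p$, put $L=\ZZ_p+\ZZ_p\theta$, and let $p^i$ be the largest power of $p$ dividing $\fb$.

If $p$ is good then $\fd=\OO=\ZZ_p[\theta]$, the pairing is perfect on this ring, and $L$ is the kernel of $\phi$. So $\kappa(\fb)=[\ZZ_p:\phi(\fb)]=p^i$. The indicator function of $\kappa(\fb)=p^a$ is $1_{p^a\mid\fb}-1_{p^{a+1}\mid\fb}$.

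Now let $p$ be bad. By non-degeneracy and compactness, $\phi(p^{-i}\fb\fd)$ has bounded index in $\phi(\fd)$. Also $L$ has finite index in $\fd\cap\ker\phi$. Hence $p^i\le\kappa(\fb)\ll p^i$, and $L+\fb\fd\supset p^{i+C}\fd$ for a constant $C$. Enlarging $C$ if necessary, we see that the indicator function of $\kappa(\fb)=p^a$ vanishes unless $a-C\le i\le a$, and depends only on the ideal $(\fb,p^{a+C+1})$. Its M\"obius transform is therefore bounded and supported on $p^{a-C}\mid\fj\mid p^{a+C+1}$.
\end{proof}

\subsection{Proof of second lemma}

\begin{proof}
The identity is local. Let the primes above $p$ have degrees $f_i$ and occur in $\fv(v)$ with exponents $e_i$. The factor of $d(|f(v)|)$ at $p$ is $1+\sum f_ie_i$. Its generating series in variables $x_i$, multiplied by $\prod(1-x_i)^2$, is a polynomial with constant term $1$. At a bad prime we let $c$ be the coefficients of this polynomial.

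Let $p$ be good. If $p\nmid v$, then the $p$-part of $\OO/\fv(v)$ is a quotient of $\ZZ_p$. So in general the $p$-part of $\fv(v)$ is $p^i\fp^{m-i}$, where $m\ge i$ and $\fp$ has degree one; if $p$ is inert we take $m=i$. The factor of $d(|f(v)|)$ is $m+2i+1$. We put $c(1)=1$ and define the other non-zero values of $c$ as follows. If $p$ splits completely, then $c(p)=-4$ and $c(p\fp)=1$ for each $\fp\mid p$. If there is just one prime $\fp$ of degree one above $p$, then $c(p\fp)=-1$. If $p$ is inert, then $c(p)=2$. The lemma reduces in these three cases to the identities
\begin{align*}
m+2i+1&=(m+1)(i+1)^2-4mi^2+(m-1)i^2+2mi(i-1),\\
m+2i+1&=(m+1)(i+1)-(m-1)i,\\
3i+1&=(i+1)+2i.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of third lemma}

\begin{proof}
Minkowski's theorem gives $\lambda(\fn)\ll D(\fn)^{1/2}\le Q^{1/2}$. A vector $v$ attaining $\lambda(\fn)$ lies in the fixed lattice $\ell^{-1}(\fd)$, and it serves for at most $d_K(\fv(v))\ll Q^\epsilon$ ideals. It remains to sum $|v|^{-\sigma}$ over the non-zero vectors of this lattice with $|v|\ll Q^{1/2}$.
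\end{proof}

\section{The terms with $h=0$}

Summing over the ideals supported above $p$, we have
\begin{equation}\label{cont}
\sum_{\fb}\frac{\cont(\fb)}{\N\fb^s}=\frac{\zeta_{K,p}(s)\zeta_p(3s-1)}{\zeta_p(3s)}\qquad(\Re s>1/3).
\end{equation}
Consider the Euler factor of $Z(z)$ at a good prime, for $\sigma\ge-2/3+\epsilon$. The terms with $\fc=1$ give (\ref{cont}) with $s=1+z$. Those with $\fc=p$ give $O(p^{-2-3\sigma/2})$, and those with $\fc=p\fp$ give $O(p^{-2-\sigma})$. The factors at bad primes converge in the same range, by Lemma 1. So $Z(z)$ is $\zeta_K(1+z)\zeta(2+3z)$ times a function which is holomorphic and bounded for $-2/3+\epsilon\le\sigma\le2$. We define $A_f$ and $B_f$ by
$$Z(z)=\frac{A_f}z+\frac{B_f}2+O(|z|)\qquad(z\to0).$$

In the part of (\ref{basic}) containing $Z$ we move the contour to $\sigma=-2/3+\epsilon$. The pole at $z=-1/3$ is cancelled by $V$. The pole at $z=0$ gives the integral in the definition of $E(w;X)$. Since $|f|^{-1/3}$ is locally integrable,
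\begin{equation}\label{dual}
E(w;X)=\frac1{\pi i}\int_{(\sigma)}X^{2+3z/2}\mathcal D(z)V(z)\frac{dz}z+O(X^{1+\epsilon})\qquad(1<\sigma<2),
\end{equation}
uniformly for $w\ll1$ supported in a fixed disc.

\section{The terms with $h\ne0$}

The lattices that matter in (\ref{dual}) have index about $X^{3/2}$ and contain a vector $h$ of length about $X^{1/2}$. For these the ideal $\fm=\fv(h)/\fb$ is small. So we switch from $\fb$ to the complementary divisor $\fm$, as is done for example in the asymptotic large sieve [CIS]. If $k=\kappa(\fb)$ then
$$\N\fb=\frac{|f(h)|}{\N\fm},\qquad D(\fb)=\frac{|f(h)|}{k\,\N\fm}.$$
Put $Y=(Xk\,\N\fm)^{1/2}$ and
$$H_z(y)=|f(y)|^{-1-z}\,\hat w_z\Big(\frac y{|f(y)|}\Big),$$
with $H_z(y)=0$ when $f(y)=0$. We detect the condition $\kappa(\fv(h)/\fm)=k$ by Lemma 1. This gives
\begin{equation}\label{switch}
X^{2+3z/2}\mathcal D(z)=X^{1/2}\sideset{}{^*}\sum_{\fc,\fm,k,\fj}\frac{c(\fc)\gamma_k(\fj)\N\fc^{z/2}}{k^{(1+3z)/2}\,\N\fm^{(1+z)/2}}\sum_{h\in\Lambda(\fm[\fc,\fj])}H_z(h/Y).
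\end{equation}
Here $[\fc,\fj]$ is the least common multiple. The star means that $r\mid k$, where $\fc=\fe r\fa$ as in Lemma 2; this is forced by $\fc\mid\fb$. Let
$$J(z)=\int_{\RR^2}\hat w_z(\xi)\,|f(\xi)|^{(z-1)/2}\,d\xi .$$

\begin{lemma}
Let $w$ be as in Theorem 2, fix $1<\sigma<2$, and let $Y>0$. If $\Lambda$ has covolume $D$ and its non-zero vectors have length at least $\lambda$, then
$$\sum_{h\in\Lambda}H_z(h/Y)=\frac{Y^2J(z)}{2D}+O\big((R|z|)^{12}(Y/\lambda)^\sigma\big).$$
The sum of the absolute values is $O_{w,z}(Y^2/D+(Y/\lambda)^\sigma)$.
\end{lemma}

We use the lemma first and prove it afterwards.

\subsection{Summing over the ideals}

In (\ref{switch}) write $k=rk'$ and $\fj=\fe rn$ with $k'\mid n$. Write $\fa=\fa_1\fa_2$, where $\fa_2$ is made up of the primes dividing $n$, and let $a_i=\N\fa_i$. Then $a_1a_2\mid r$, $a_2\mid n$, and $[\fc,\fj]=\fe rn\fa_1$. Hence
$$\lambda(\fm[\fc,\fj])\gg rn\,\lambda(\fm\fa_1),\qquad D(\fm[\fc,\fj])\gg\frac{(rn)^2\,\N(\fm\fa_1)}{\cont(\fm\fa_1)}.$$
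The error terms from Lemma 4 contribute at most a constant times
$$(R|z|)^{12}X^{(1+\sigma)/2}\sum_{r,n,\fa_1,\fa_2,\fm}\frac{(a_1a_2)^{\sigma/2}(rn)^\epsilon}{r^{(1+\sigma)/2}\,n^\sigma\,\N\fm^{1/2}\,\lambda(\fm\fa_1)^\sigma}.$$
Take $\epsilon$ small in terms of $\sigma-1$. Summing over $r$, $n$ and $\fa_2$ in turn, and putting $\fn=\fm\fa_1$, we bound the sum by
$$\sum_\fn \N\fn^{-1/2+\epsilon}\lambda(\fn)^{-\sigma}.$$
This converges by Lemma 3.

The main terms from Lemma 4 contribute $\frac12X^{3/2}J(z)M(z)$, where
$$M(z)=\sideset{}{^*}\sum_{\fc,\fm,k,\fj}\frac{c(\fc)\gamma_k(\fj)\,\N\fc^{z/2}\,k^{(1-3z)/2}\,\N\fm^{(1-z)/2}}{D(\fm[\fc,\fj])}.$$
Here $r$ and $n$ occur with exponents $-3/2+\epsilon$ and $-2+\epsilon$. The same steps bound the sum of the absolute values by $\sum_\fn\cont(\fn)\N\fn^{-(1+\sigma)/2+\epsilon}$, which converges. These two estimates also show that (\ref{switch}) converges absolutely, which justifies the rearrangement. Taking $\sigma$ close to $1$ in (\ref{dual}), we obtain
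\begin{equation}\label{asym}
E(w;X)=C(w)X^{3/2}+O(R^{12}X^{1+\epsilon}),
\end{equation}
where
$$C(w)=\frac1{2\pi i}\int_{(\sigma)}M(z)J(z)V(z)\frac{dz}z .$$

\subsection{Proof of Lemma 4}

\begin{proof}
Put $\xi=y/|f(y)|$, so that $|\xi|\gg|f(y)|^{-2/3}$. Since $\hat w_z$ is a Schwartz function, $H_z$ is smooth on $\RR^2$. The function $\hat w_z$ and its first two derivatives are $O((R|z|)^{10}(1+|\xi|)^{-10})$. Therefore, for $0\le j\le2$,
$$|\nabla^jH_z(y)|\ll(R|z|)^{12}\,|y|^{2j}\,|f(y)|^{-1-\sigma-j}(1+|\xi|)^{-8}.$$
We suppress the factor $(R|z|)^{12}$ from now on. The right side is bounded for $|y|\le1$. For $|y|\ge1$ it is at most $|y|^{2j}(|f(y)|+|y|)^{-1-\sigma-j}$. The set where $|y|\asymp\rho$ and $|f(y)|\le t$ has area $O(t/\rho)$. So the integral over $|y|\asymp\rho\geq 1$ is $O(\rho^{j-1-\sigma})$. It follows that $\int|\nabla^jH_z|\ll1$ for $j\le2$, and that $H_z(y)\ll(1+|y|)^{-1-\sigma}$. The last bound gives the assertion about absolute values, since a disc of radius $t$ about the origin contains $O(t^2/D+t/\lambda)$ non-zero lattice points.

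We have $|f(y)|=|f(\xi)|^{-1/2}$ and $dy=\frac12|f(\xi)|^{-1}d\xi$. Hence $\int H_z=\frac12J(z)$.

If $Y\le\lambda$, then the sum and the main term are both $O((Y/\lambda)^2)$, as $H_z(0)=0$. If $Y>\lambda$, take a basis $b_1,b_2$ of $\Lambda$ with $|b_1||b_2|\ll D$. We apply the first order Euler--Maclaurin formula in each of the two coordinates. The sum then differs from the main term by
$$\ll\frac{Y(|b_1|+|b_2|)}D\int|\nabla H_z|+\frac{|b_1||b_2|}D\int|\nabla^2H_z|\ll\frac Y\lambda.\qedhere$$
\end{proof}

\section{Local considerations}

The series $M(z)$ is an Euler product. In this section all ideals are supported above one prime $p$, and we define $\fv(h)$ for $h\in\ZZ_p^2$ in the obvious way. The closure $\Lambda_p(\fn)$ of $\Lambda(\fn)$ in $\ZZ_p^2$ has volume $1/D(\fn)$. Carrying out the sum over $\fj$, we find that the factor at $p$ is
$$M_p(z)=\sum_{\fc\mid\fb}\sum_\fm c(\fc)\,\N\fc^{z/2}\kappa(\fb)^{(1-3z)/2}\,\N\fm^{(1-z)/2}\vol\{h\in\ZZ_p^2:\fv(h)=\fb\fm\}.$$

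Let $-1/4\le\sigma\le2$ and let $p$ be good. When $\fc=1$, the volumes with given $\fm$ and $k=\kappa(\fb)$ add up to $(1-p^{-2})/(k^2D(\fm))$. By (\ref{cont}) these terms contribute
\begin{equation}\label{cone}
(1-p^{-2})\,\zeta_{K,p}\Big(\frac{1+z}2\Big)\zeta_p\Big(\frac{1+3z}2\Big).
\end{equation}
When $\fc\ne1$ we replace $\fb$ and $h$ by $p\fb$ and $ph$. Then $\fc=p$ contributes $c(p)p^{-3/2}$ times (\ref{cone}). Similarly $\fc=p\fp$ contributes $c(p\fp)p^{(z-3)/2}$ times the part of the sum for (\ref{cone}) in which $\fp\mid\fb$. That part is always $O(1)$, and we claim that it is $O(1/p)$ for $\sigma\ge0$. Indeed the terms with $k>1$ give $O(p^{-3/2})$, and those with $k=1$ give at most
$$\sum_\fm\frac{\N\fm^{(1-\sigma)/2}}{D(\fp\fm)}=p^{(\sigma-1)/2}\sum_{\fp\mid\fn}\frac{\cont(\fn)}{\N\fn^{(1+\sigma)/2}}\ll\frac1p .$$
Thus $M_p(z)$ is (\ref{cone}) times $1+O(p^{-3/2})$. At a bad prime the volumes with given $\fc$, $\fm$ and $k$ add up to $O(1/(k^2D(\fm)))$, so $M_p(z)$ converges absolutely in the same strip. We conclude that
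\begin{equation}\label{continue}
M(z)=\zeta_K\Big(\frac{1+z}2\Big)\zeta\Big(\frac{1+3z}2\Big)\mathcal A(z),
\end{equation}
where the Euler product $\mathcal A(z)$ converges absolutely and is bounded for $-1/4\le\sigma\le2$.

To evaluate the factors at $z=0$ we use the following identity. For $p\le\infty$ and a Schwartz--Bruhat function $F$ on $\QQ_p^2$,
\begin{equation}\label{period}
\int\hat F(\xi)\,|f(\xi)|_p^{-1/2}\,d\xi=\int F(x)\,\Omega_p(x)\,dx .
\end{equation}
For the proof, put $\xi=(rt,r)$. The left side becomes
$$\int|f(t,1)|_p^{-1/2}\int\hat F(rt,r)\,|r|_p^{-1/2}\,dr\,dt .$$
The distribution $|r|_p^{-1/2}$ is its own Fourier transform. So the inner integral is $\int F(x)|x_1-tx_2|_p^{-1/2}dx$. This is $O((1+|t|_p)^{-1/2})$ even with $|F|$ in place of $F$, and (\ref{period}) follows from Fubini's theorem.

For $p=\infty$ we deduce that $J(0)=\int w\,\Omega_\infty$. For finite $p$, note that $\kappa(\fb)\N\fm=|f(h)|_p^{-1}/D(\fb)$ when $\fv(h)=\fb\fm$. We apply (\ref{period}) to the indicator function of $\Lambda_p(\fb)$ and find that
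\begin{align*}
M_p(0)&=\sum_{\fc\mid\fb}c(\fc)D(\fb)^{-1/2}\int_{\Lambda_p(\fb)}|f(h)|_p^{-1/2}\,dh\\
&=\sum_{\fc\mid\fb}c(\fc)\int_{\Lambda_p(\fb)}\Omega_p(x)\,dx=\tau_p .
\end{align*}
The last step is Lemma 2. Hence $M(0)=2\mathfrak S$.

\section{Poles}

It remains to evaluate $C(w)$. The function $J(z)$ is holomorphic for $\sigma>-1/3$, with polynomial growth in vertical strips. By (\ref{continue}) the only possible poles of $M(z)$ with $0\le\sigma\le2$ are simple ones at $z=1$ and $z=1/3$. The first is cancelled by $J(1)=w_1(0)=0$, and the second by $V$. So we may move the contour to the imaginary axis, collecting half of the residue at $z=0$. Writing $F=MJ$, we get
$$C(w)=\frac{F(0)}2+\frac1{2\pi i}\int_0^\infty\big(F(it)-F(-it)\big)(1+9t^2)e^{-\Delta t^2}\frac{dt}t .$$
Now $E(w;X)$ does not depend on $\Delta$, so by (\ref{asym}) neither does $C(w)$. Letting $\Delta\to\infty$ gives $C(w)=\frac12M(0)J(0)=\mathfrak S\int w\,\Omega_\infty$. This proves Theorem 2.

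\section{Sharp cutoffs}

We turn to Theorem 1. Let $L_1,\dots,L_m$ be affine forms which define the sides of $\mathcal P$, the two coordinate axes, and the real lines on which $f$ vanishes. We scale them so that $|L_i|\le1/2$ on $\mathcal P$. Let $\chi\ge0$ be smooth and supported in $[1/2,2]$, with $\sum_{j\in\ZZ}\chi(2^jt)=1$ for $t>0$. Away from the lines, $1_{\mathcal P}$ is the sum of the smooth functions
\begin{equation}\label{piece}
w(x)=1_{\mathcal P}(x)\prod_{i=1}^m\chi\big(2^{j_i}|L_i(x)|\big)\qquad(j_1,\dots,j_m\ge0).
\end{equation}
To each of these we attach $R=\max_i2^{j_i}$. Let $P=X^{\delta_1}$, where $\delta_1>0$ is a sufficiently small constant.

\begin{proposition}
If $w$ is given by (\ref{piece}) and $X^{1/100}<R\le X^{1/2}P$, then $E(w;X)\ll X^{3/2}P^{-1/20}$.
\end{proposition}

\begin{proof}[Proof of Theorem 1]
The functions with $R>X^{1/2}P$ are supported within $O(X^{-1/2}P^{-1})$ of the lines. By the divisor bound they contribute $O(X^{3/2+\epsilon}/P)$ in total, and so do the points on the lines. There are $O((\log X)^m)$ other functions. For those with $R>X^{1/100}$ we use the proposition. For the rest we have $|f|\gg R^{-3}$ on the support, so Theorem 2 applies with error $O(R^{36}X^{1+\epsilon})$.

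These last functions add up to $1_{\mathcal P}$ outside a set of area $O(X^{-1/100})$. For any measurable $B\subset\mathcal P$ we have $\int_B\Omega_\infty\ll\vol(B)^{1/2}$, as we see by integrating over $x$ before $t$. So their main terms add up to the one in Theorem 1, with an error $O(X^{3/2-1/200})$.
\end{proof}

From now on $w$ is as in the proposition. Let $\Phi$ be the maximum of $|f|$ on its support. Put
$$\mathcal U=\{u\in\RR^2:|L_i(u)-L_i(0)|\le2^{-j_i}\text{ for all }i\},\qquad\|\xi\|=\max_{u\in\mathcal U}|u\wedge\xi| .$$
Then $|\xi|/R\ll\|\xi\|\ll|\xi|$ and $\vol\mathcal U\ll1/R$. The unit ball of $\|\cdot\|$ has area $\asymp1/\vol\mathcal U$. It contains a disc of fixed radius, so its diameter is $O(1/\vol\mathcal U)$.

The support of $w$ lies in a translate of $4\,\mathcal U$. If $x$ is in the support and $u\in\mathcal U$, then $|L(u)|\ll|L(x)|$ for each linear factor $L$ of $f$. (For a complex factor this holds because the axes are among our lines.) Integrating by parts three times in a direction $u\in\mathcal U$, we obtain
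\begin{equation}\label{major}
\hat w_z(\xi)\ll(1+|z|)^3\,\Phi^{\sigma/2}\,\mu(\xi),\qquad\mu(\xi)=\frac{\vol\mathcal U}{(1+\|\xi\|)^3},
\end{equation}
for $0<\sigma\le2$. Note that $\int\mu\ll1$.

\section{The terms with $h\neq0$, again}

\subsection{Lifting the frequencies to $K$}

Let $K_\RR=K\otimes\RR$, and let $\phi$ be the coefficient of $\theta^2$ as before. Define $\pr:K_\RR\to\RR^2$ by
$$v\wedge\pr(\omega)=\phi(\omega\,\ell(v)).$$
This map is onto and has kernel $\RR$. If $\xi=\pr(\omega)$, then a direct calculation with the three conjugates gives
\begin{equation}\label{diff}
\omega_1-\omega_2=(\theta_1-\theta_2)(\xi_1-\theta_3\xi_2),
\end{equation}
and likewise for the other two differences.

Let $\fd^*$ be the fractional ideal dual to $\fd$ under the pairing $\phi(\alpha\beta)$, and write $\fd^*\cap\QQ=t_0\ZZ$ with $t_0>0$. Choose finitely many $\alpha_i\in K$ such that the $\pr(\alpha_i)$ represent $\ZZ^2/\pr(\fd^*)$. On $\ZZ^2$ the indicator function of $\Lambda(\fb)$ is the average of $e(-v\wedge\pr(\alpha))$ over $\alpha\in\fb^{-1}\fd^*/\fd^*$. Comparing Poisson summation on $\ZZ^2$ with Poisson summation on $\Lambda(\fb)$, we see that
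\begin{equation}\label{lift}
\frac1{D(\fb)}\sum_{h\in\Lambda(\fb)}F\Big(\frac h{D(\fb)}\Big)=\frac1{\N\fb}\sum_i\ \sum_{\alpha\in(\alpha_i+\fb^{-1}\fd^*)/t_0\ZZ}F(\pr\alpha)
\end{equation}
for Schwartz functions $F$, and hence as an identity of measures. For given $\fc$ and $i$ define the denominator of $\alpha\in K$ to be
$$\fq(\alpha)=\{\beta\in\OO:\beta(\alpha-\alpha_i)\in\fc^{-1}\fd^*\}.$$
If $\fb=\fc\fa$, then $\alpha$ occurs in (\ref{lift}) exactly when $\fq(\alpha)\mid\fa$. Summing over $\fa$ gives
$$\mathcal D(z)=\zeta_K(1+z)\sum_\fc\frac{c(\fc)}{\N\fc^{1+z/2}}\sum_i\ \sum_{\alpha\in(K\setminus\QQ)/t_0\ZZ}\frac{\hat w_z(X\pr\alpha)}{\N\fq(\alpha)^{1+z}} .$$
We insert the factors $\chi(\N\fq(\alpha)/Q)$, where $Q$ runs over the powers of $2$. This splits the integral in (\ref{dual}) into blocks indexed by $(\fc,Q)$.

\subsection{Discarding blocks}

In each block we may move the contour to $\sigma=\epsilon$ or to $\sigma=2$. By (\ref{major}) and (\ref{lift}) the block is
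\begin{equation}\label{block}
\ll X^\epsilon\sum_{\fb=\fc\fq,\ \N\fq\asymp Q}|c(\fc)|\,\mathcal T(\fb)\min\Big(1,\frac{\Phi X^3}{n^2}\Big),
\end{equation}
where $n=\N\fb/\N\fc^{1/2}$ and
$$\mathcal T(\fb)=\frac{X^2}{D(\fb)}\sum_{0\ne h\in\Lambda(\fb)}\mu\Big(\frac{Xh}{D(\fb)}\Big).$$

Write $\fb=k\fb_0$ with $k=\cont(\fb)$. If $p$ is good and $p\fp\mid\fb$, then $p^2\mid k$ or $\fp\mid\fb_0$. So $\N\fc\ll k^3(k,\N\fb_0)$, and
$$\frac{k^{3/2}\,\N\fb_0}{(k,\N\fb_0)^{1/2}}\ll n\le k^3\,\N\fb_0 .$$
Restrict to dyadic ranges $k\asymp k_0$ and $\N\fb_0\asymp Q_0$. With $h=kh'$ we have
$$\mathcal T(\fb)\ll\frac{X^2}{k_0^2Q_0}\sum_{0\neq h'\in\ell^{-1}(\fb_0\fd)}\mu\Big(\frac{Xh'}{k_0Q_0}\Big).$$
Each $h'$ lies in the fixed lattice $\ell^{-1}(\fd)$ and occurs for $O(|h'|^\epsilon)$ ideals $\fb_0$. That lattice has $O((t^2+t)/\vol\mathcal U)$ non-zero points with $\|h'\|\le t$. Also $\sum_{k\asymp k_0}(k,\N\fb_0)\ll k_0Q_0^\epsilon$ and $\sum_{\fc\mid\fb}|c(\fc)|\ll k^\epsilon$. So the terms of (\ref{block}) in these ranges, taken over all blocks, add up to
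\begin{equation}\label{dyadic}
\ll(k_0Q_0X)^\epsilon\,(k_0Q_0+X)\min\Big(1,\frac{\Phi X^3}{k_0^3Q_0^2}\Big).
\end{equation}

The term $X$ in (\ref{dyadic}) contributes $O(X^{1+\epsilon})$ in all. The term $k_0Q_0$, summed over $Q_0$, contributes $O(\Phi^{1/2}X^{3/2+\epsilon}k_0^{-1/2+\epsilon})$. This proves the proposition if $\Phi\le1/P$. It also disposes of the ranges $k_0>P^{1/8}$, and in particular of the blocks with $\N\fc>P$. Suppose that $k_0\le P^{1/8}$. If $n\ll X^{3/2}/P$ then $k_0Q_0\ll X^{3/2}/P$, and if $n\gg X^{3/2}P$ then $Q_0\gg X^{3/2}P/k_0^3$. In either case (\ref{dyadic}) sums to an acceptable amount.

We may therefore assume that
\begin{equation}\label{left}
\Phi>1/P,\qquad\N\fc\le P,\qquad X^{3/2}P^{-2}\le Q\le X^{3/2}P .
\end{equation}
Below, $C$ and $\eta$ are positive constants, independent of $\delta_1$, whose values may change from line to line. There are $P^{O(1)}$ blocks left. We put each of them on the line $\sigma=1$, where $X^{2+3z/2}Q^{-1-z}\ll X^{1/2}P^C$. Let $U(t)=\chi(t)t^{-1-z}$. Since $R>X^{1/100}$ and $\delta_1$ is small, the proposition follows once we show, for each $\fc$, $i$ and $Q$, that
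\begin{equation}\label{goal}
\sum_{\alpha\in(K\setminus\QQ)/t_0\ZZ}U\Big(\frac{\N\fq(\alpha)}Q\Big)\hat w_z(X\pr\alpha)\ll(P|z|)^C\,XR^{-\eta}.
\end{equation}

\section{Equidistribution}

Let $G=\mathrm{SL}_2(K_\RR)$ and $G_0=\mathrm{SL}_2(\RR)\subset G$. For $x\in K_\RR$ and real $y>0$ put
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad\bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.$$
For a positive integer $q$ let $\Gamma\subset\mathrm{SL}_2(\OO)$ and $\Gamma'\subset\mathrm{SL}_2(\ZZ)$ be the principal congruence subgroups of level $q$. They have index $q^{O(1)}$. We give $\Gamma\backslash G$ and $\Gamma'\backslash G_0$ their invariant probability measures. For a smooth function $F$ on $\Gamma\backslash G$ let $\mathcal S(F)$ be the largest supremum of its left-invariant derivatives up to a fixed order. This order may increase from line to line.

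We need the decay of matrix coefficients, in the form
\begin{equation}\label{mix}
\int F_1(xg)\overline{F_2(x)}\,dx=\int F_1\int\overline{F_2}+O\big(|g|^{-\eta}\mathcal S(F_1)\mathcal S(F_2)\big).
\end{equation}
Here $|g|$ is a matrix norm, and the estimate is uniform in $q$. It is a standard consequence of the Gelbart--Jacquet bound [GJ]; see [V, Section 9].

\subsection{Two lemmas}

In both lemmas $B\ge2$, the level satisfies $q\le B$, and $0\neq\omega\in K_\RR$ has $|\omega_i-\omega_j|\ge|\omega|/B$ for $i\ne j$.

\begin{lemma}
We have
$$\int_{\Gamma'\backslash G_0}F(g\,n(\omega))\,dg=\int F+O\big(B^C|\omega|^{-\eta}\mathcal S(F)\big).$$
\end{lemma}

For $Y>0$ define
$$\Xi_F(\omega)=\frac1q\int_0^qF\big(n(t)a(1/Y)n(\omega)\big)\,dt .$$

\begin{lemma}
If $\int F=0$ and $|\omega|^2\le BY$, then
$$\int_1^2|\Xi_F(s\omega)|\,ds\ll B^C|\omega|^{-\eta}\mathcal S(F).$$
\end{lemma}

The first lemma is proved by the thickening argument of [EM]; see also [DRS]. The second uses the method of averaging along a unipotent flow from [V].

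\subsection{Proof of Proposition 1}

\begin{proof}
We must establish (\ref{goal}). Let
$$\mathfrak M=\{(\beta_1,\beta_2)\in K^2:\beta_2\in\OO,\ \beta_1-\alpha_i\beta_2\in\fc^{-1}\fd^*\}.$$
Choose an integer $q_1\ll P$ with $q_1\OO^2\subset\mathfrak M\subset q_1^{-1}\OO^2$ and $q_1\in t_0\ZZ$. We take $q=q_1^2$, so that $\Gamma$ preserves $\mathfrak M$.

For $0\ne v\in K^2$ let $I(v)=\{\beta\in K:\beta v\in\mathfrak M\}$. In particular $I((\alpha,1))=\fq(\alpha)$. For $g\in G$ write $g^{-1}v=(\beta_1,\beta_2)$ and put
$$\nu_v(g)=\N I(v)\,|\N\beta_2|,\qquad x_v(g)=\beta_1/\beta_2,$$
the latter when $\nu_v(g)\ne0$. These depend only on the point of $\mathbb P^1(K)$ defined by $v$. If $v$ and $v'$ define different points, then $\det(v,v')I(v)I(v')$ is a non-zero ideal contained in $q^{-1}\OO$. Hence
$$|\N(x_v-x_{v'})|\ge q^{-3}(\nu_v\nu_{v'})^{-1}.$$
So for each $g$ the points $x_v(g)$ with $\nu_v(g)\le2$ are $\gg1/q$ apart.

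Let $Y=Q^{2/3}$, so that $X/Y$ and $Y/X$ are $P^{O(1)}$. For $g=n(t)a(1/Y)n(\omega)$ and $v=(\alpha,1)$ we have
$$x_v(g)=Y(\alpha-t)-\omega,\qquad\nu_v(g)=\N\fq(\alpha)/Q .$$
By the spacing just proved, only $O(qY)$ elements of $\QQ/t_0\ZZ$ have $\N\fq(\alpha)\le2Q$. Since $\hat w_z(0)\ll1/R$, we may extend the sum in (\ref{goal}) to all of $K/t_0\ZZ$.

Put $W(\xi)=\hat w_z(X\xi/Y)$. As $w$ has bounded support, $W=W*\psi$ for a Schwartz function $\psi$ whose seminorms are $P^{O(1)}$. Fix $\psi_0\in C_c^\infty(\RR)$ with integral $1$, and define
$$F(g)=\sum_{v\in\mathbb P^1(K)}\psi\big(\pr x_v(g)\big)\,\psi_0\big(\tfrac13\operatorname{Tr}x_v(g)\big)\,U\big(\nu_v(g)\big).$$
This is a smooth function on $\Gamma\backslash G$. The derivatives of $x_v$ and $\log\nu_v$ along the Lie algebra are polynomials in $x_v$. So the spacing of the $x_v$ gives $\mathcal S(F)\ll(P|z|)^C$. Unfolding the integral over $t$, we find that
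$$\Xi_F(\omega)=\frac1{t_0Y}\sum_{\alpha\in K/t_0\ZZ}U\Big(\frac{\N\fq(\alpha)}Q\Big)\psi(Y\pr\alpha-\pr\omega).$$
Let $\omega(\xi)$ be the element of trace zero with $\pr\omega(\xi)=\xi$. The extended sum in (\ref{goal}) is therefore
$$t_0Y\int W(\xi)\,\Xi_F(\omega(\xi))\,d\xi .$$
We have $\int W=0$, because $w_z(0)=0$. So we may replace $F$ by $F_0=F-\int F$. Now use (\ref{major}) and the fact that $\mu(s\xi)\asymp\mu(\xi)$ for $1\le s\le2$. The sum is
\begin{equation}\label{last}
\ll(P|z|)^CX\int\mu(\xi)\int_1^2\big|\Xi_{F_0}\big(s\,\omega(Y\xi/X)\big)\big|\,ds\,d\xi .
\end{equation}

Let $P_1\ge1$, and call $\xi$ \emph{regular} if $|\xi|\le RP_1$ and $|f(\xi)|\ge(R/P_1)^3$. We claim that the other $\xi$ have $\mu$-measure $O(1/P_1)$. This is clear for $|\xi|>RP_1$, since then $\|\xi\|\gg P_1$. For the second condition, recall from (\ref{left}) that $\Phi>1/P$. So $2^{j_i}\ll P$ for the lines on which $f$ vanishes, and the line with $2^{j_i}=R$ is a side of $\mathcal P$ or an axis. A unit vector $u_0$ along it has $f(u_0)\ne0$ and $\|u_0\|\ll1/R$. On any segment $\{\xi+tu_0:|t|\le R\}$ the function $\mu$ varies by a bounded factor. On this segment $f$ is a cubic in $t$ with leading coefficient $f(u_0)$, so $|f|<(R/P_1)^3$ on a proportion $O(1/P_1)$ of it. This proves the claim.

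For regular $\xi$ we apply Lemma 6 with $B=(PP_1)^C$. Its hypotheses hold by (\ref{diff}) and because $R\le X^{1/2}P$. Also $|\omega(Y\xi/X)|\ge R/B$. For the other $\xi$ we bound $\Xi_{F_0}$ by $\mathcal S(F_0)$. Thus (\ref{last}) is
$$\ll(P|z|)^CX\big(P_1^{-1}+P_1^CR^{-\eta}\big).$$
Taking $P_1$ to be a small power of $R$ gives (\ref{goal}).
\end{proof}

\subsection{Proof of first lemma}

\begin{proof}
We may assume that $r=|\omega|\ge1$. Put $\omega'=\omega/r$. Since $n(\omega)=a(r)n(\omega')a(1/r)$ and $a(r)\in G_0$, the integral is
$$\int_{\Gamma'\backslash G_0}F\big(g\,n(\omega')a(1/r)\big)\,dg .$$
Let $G^-$ be the lower triangular subgroup of $G$. Conjugate the standard basis of the Lie algebra of $G_0$ by $n(-\omega')$. The upper right entries of the resulting matrices are $1$, $2\omega'$ and $-\omega'^2$. These form a basis of $K_\RR$ with determinant $\gg B^{-3}$. Hence, if $\rho\le B^{-C}$, the map $(g,b)\mapsto g\,n(\omega')b$ is a diffeomorphism from the product of the $\rho$-balls about the identity in $G_0$ and $G^-$ onto an open subset of $G$. Its derivatives and those of its inverse are $B^{O(1)}$.

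We discard a part of mass $O(\rho)$ near the cusps of $\Gamma'\backslash G_0$. By a partition of unity we write the rest of the measure as a sum of $(B/\rho)^{O(1)}$ smooth pieces. Each piece is supported on a $\rho$-ball about a matrix of norm $(B/\rho)^{O(1)}$.

If $b$ is in the $\rho$-ball of $G^-$ then $a(r)\,b\,a(1/r)=1+O(\rho)$. So we may replace $g\,n(\omega')$ by $g\,n(\omega')b$ and average smoothly over $b$, at a cost $O(\rho\,\mathcal S(F))$. The integral becomes
$$\int_{\Gamma\backslash G}F(x\,a(1/r))\,\Theta(x)\,dx,$$
where $\int\Theta=1+O(\rho)$ and $\mathcal S(\Theta)\ll(B/\rho)^C$. By (\ref{mix}) this is
$$\int F+O\big((\rho+(B/\rho)^Cr^{-\eta})\,\mathcal S(F)\big).$$
We finish by taking $\rho$ to be $B^{-C}$ times a small negative power of $r$.
\end{proof}

\subsection{Proof of second lemma}

\begin{proof}
We may assume that $|\omega|\ge1$. Let $1\le T\le|\omega|$ and put $g_{t,s}=n(t)a(s/Y)$. We have $n(s\omega)=a(s)n(\omega)a(1/s)$, and multiplying $g_{t,s}$ on the right by $n(r)$, with $r$ real, only translates $t$. Hence
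$$\Xi_F(s\omega)=\frac1q\int_0^q\frac1T\int_0^TF\big(g_{t,s}\,n(\omega+r)\,a(1/s)\big)\,dr\,dt .$$
Let $0\le u\le1/(BY)$, so that $u\le|\omega|^{-2}$. For $x=\omega+r$ we have
$$n(x)=\bar n(u)\,n(x)\begin{pmatrix}1+ux&ux^2\\-u&1-ux\end{pmatrix}.$$
The last matrix is bounded, and it changes by $O(T/|\omega|)$ as $r$ runs over $[0,T]$. So the average over $r$ is
$$\frac1T\int_0^TF\big(g_{t,s}\,\bar n(u)\,n(\omega)\,n(r)\,b\big)\,dr+O\Big(\frac{T}{|\omega|}\,\mathcal S(F)\Big),$$
where $b$ does not depend on $r$ and lies in a fixed compact set.

Let $\mathcal C$ be a compact neighbourhood of that set, and define
$$F_1(g)=\sum_{\partial}\int_{\mathcal C}\Big|\frac1T\int_0^T(\partial F)(g\,n(r)\,b)\,dr\Big|^2db,$$
where $\partial$ runs over a basis of the left-invariant differential operators of order at most $9=\dim G$. By Sobolev's inequality in the variable $b$, the square of the absolute value of the last average is $O(F_1(g_{t,s}\bar n(u)n(\omega)))$. We have $\mathcal S(F_1)\ll T^C\mathcal S(F)^2$. Each $\partial F$ has mean zero, so expanding the square and using (\ref{mix}) gives $\int F_1\ll T^{-\eta}\mathcal S(F)^2$.

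We now average over $t$, $s$ and $u$. Observe that
$$g_{t,s}\,\bar n(u)=n(t)\,a(s)\,\bar n(uY)\,a(1/Y).$$
Here $(t,s,uY)$ runs over $[0,q]\times[1,2]\times[0,1/B]$, and these are coordinates on an open subset of $G_0$. So the point $n(t)a(s)\bar n(uY)$ is distributed on $\Gamma'\backslash G_0$ with density $O(B^C)$. Right translation by $a(1/Y)$ preserves this bound. Since $F_1\ge0$, Cauchy's inequality and Lemma 5 give
\begin{align*}
\Big(\int_1^2|\Xi_F(s\omega)|\,ds\Big)^2&\ll B^C\int_{\Gamma'\backslash G_0}F_1(g\,n(\omega))\,dg+\frac{T^2}{|\omega|^2}\,\mathcal S(F)^2\\
&\ll B^C\big(T^{-\eta}+T^C|\omega|^{-\eta}\big)\mathcal S(F)^2 .
\end{align*}
The lemma follows on taking $T$ to be a small power of $|\omega|$.
\end{proof}

\section{Conclusion}

After Poisson summation, the divisor sum over $f$ has two sources of main terms. The zero frequency gives the terms of sizes $X^2\log X$ and $X^2$. The non-zero frequencies are the short vectors of the lattices $\Lambda(\fb)$. Counted by means of the complementary ideal, they give the term of size $X^{3/2}$, whose coefficient is a regularized product of local elliptic integrals. The sides of the polygon introduce higher frequencies, and these cancel with a power saving.

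We have not tried to optimize $\delta$. It would be interesting to know whether the error term $O(X^{1+\epsilon})$ of Theorem 2 holds for the square, and whether Theorem 1 extends to regions with curved boundary. For reducible forms the frequencies with $f(h)=0$ would need a separate treatment.

\end{document}
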